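\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\AU}{A_{\cU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}

\title{Cartan subalgebras in simple UHF-stable groupoid $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

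\begin{document}

\begin{abstract}
Let $A$ be the reduced $C^*$-algebra of a twisted \'etale groupoid that is amenable at infinity. We prove that if $A$ is unital and simple, then $A\otimes M_{n^\infty}$ has a Cartan subalgebra for every $n\geq2$. The groupoid need not be effective or amenable, and its isotropy may be far from abelian. In particular, $C^*_r(G)\otimes M_{n^\infty}$ has a Cartan subalgebra for every exact $C^*$-simple group $G$. For a free group $G$, this holds although neither $C^*_r(G)$ nor the $\mathrm{II}_1$ factor generated by the tensor product has one. We also treat self-similar graphs over arbitrary exact groups. The proof builds a new Cartan pair of Cuntz--Pimsner type and identifies its ambient algebra by an intertwining argument.
\end{abstract}

\maketitle

\section{Introduction}

By Renault's theorem \cite{Renault}, a separable $C^*$-algebra has a Cartan subalgebra exactly when it is the reduced algebra of a twist over an \emph{effective} Hausdorff \'etale groupoid. Many algebras come with a natural groupoid model that is not effective. Group algebras are the extreme case, and the self-similar graph algebras of Exel and Pardo \cite{EP} supply many more. One would like to know when such a model can be exchanged for an effective one.

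Two general methods are available. The first looks for an open abelian normal subgroupoid whose algebra is Cartan \cite{BNRSW,DGNRW,DWZ}. Archey, Duwenig, Hua, McCormick, Norton and Yang \cite{ADHMNY} carry this out, under dynamical hypotheses, for self-similar actions of $\Z$ and for genuine actions of abelian groups. The second uses classification. Every classifiable simple $C^*$-algebra has a Cartan subalgebra by work culminating in \cite{Li}, and even a $C^*$-diagonal \cite{ES}. The first method needs a large abelian part in the isotropy, and the second needs nuclearity.

Where neither applies, von Neumann algebras suggest a negative answer. The free group factors $L(\F_k)$ have no Cartan subalgebra \cite{Voi96}, and Li and Renault showed the same for $C^*_r(\F_k)$ \cite{LR}. Ozawa and Popa proved that the obstruction survives tensoring with the hyperfinite $\mathrm{II}_1$ factor \cite{OP}. The corresponding test case for $C^*$-algebras is $C^*_r(\F_k)\otimes M_{n^\infty}$. It is the gauge-invariant core of the reduced algebra of a very simple self-similar graph, the trivial action of $\F_k$ on $n$ loops. We show that it does have a Cartan subalgebra, as a case of a general theorem.

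\begin{mainthm}[Theorem~\ref{thm:main} and Lemma~\ref{lem:cover}]\label{A}
Let $\Sigma$ be a twist over a second countable Hausdorff \'etale groupoid $\cG$ that has compact unit space and is amenable at infinity. If $A=C^*_r(\cG,\Sigma)$ is simple, then $A\otimes M_{n^\infty}$ has a Cartan subalgebra for every $n\geq2$. In particular, if $A$ absorbs a UHF algebra of infinite type, then $A$ has a Cartan subalgebra.
\end{mainthm}

Amenability at infinity is the groupoid form of exactness. It holds for amenable groupoids and for all transformation groupoids of exact groups. For inner amenable groupoids it is equivalent to exactness of $C^*_r(\cG)$ \cite{AD}. When $A$ is nuclear, Theorem~\ref{A} follows from \cite{BL,Li}. Its main interest is for stably finite non-nuclear algebras, where it was, as far as we know, open even in the following case.

\begin{mainthm}[Subsection~\ref{ssec:groups}]\label{B}
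Let $G$ be a countable exact $C^*$-simple group and let $n\geq2$. Then $C^*_r(G)\otimes M_{n^\infty}$ has a Cartan subalgebra. If $G=\F_k$ with $2\leq k<\infty$, then this algebra has no $C^*$-diagonal, and the factor generated by its tracial representation has no Cartan subalgebra.
\end{mainthm}

Thus the direct $C^*$-analogue of the Ozawa--Popa theorem is false. There is no conflict with \cite{OP}. The isotropy of an effective groupoid is confined to a meagre set of units, but that set can have positive measure. Group actions with this behaviour are called allosteric; see \cite{Joseph}.

For self-similar graphs we need no commutativity of the group and no condition on infinite paths. Write $\cG_{G,E}$ for the path groupoid of $(G,E)$ as in \cite{EP,ADHMNY}. By the \emph{core} of $C^*_r(\cG_{G,E})$ we mean the algebra of the open subgroupoid on which the integer lag is zero.

\begin{mainthm}[Subsection~\ref{ssec:ss}]\label{C}
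Let $(G,E)$ be a pseudo-free self-similar graph, where $G$ is countable and exact and $E$ is finite and source-free. Let $A$ be either $C^*_r(\cG_{G,E})$ or its core. If $A$ is simple, then $A\otimes M_{n^\infty}$ has a Cartan subalgebra for every $n\geq2$.
\end{mainthm}

The proof of Theorem~\ref{A} does not stay inside $\cG$. We first write $A=P/I$, where $P$ consists of sequences of finite matrices obtained by truncating a regular representation. The isotropy of $\cG$ is then present only in the limit. The cost is that $P$ has many traces that $A$ lacks. We remove them by adjoining operators that conjugate $I$ into a UHF tensor factor, under a projection of trace $1-1/n$. The resulting algebra $B$ is simple and has an evident Cartan subalgebra. Finally, in the ultrapower of $B$, the new operators can be completed to a partial isometry whose defect projection carries a copy of $A$. This leads to $B\cong A\otimes M_{n^\infty}$.

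Several ingredients are borrowed. The truncation comes from Voiculescu's quasidiagonality of cones \cite{Voi91}, and Proposition~\ref{prop:Z} uses Goodearl's construction \cite{Goodearl}. Kumjian \cite{Kumjian} used Pimsner algebras to embed a given algebra in a simple one. Lemma~\ref{lem:absorb} adapts the excision argument of Matui and Sato \cite{MS}. Lemma~\ref{lem:stable} adapts the stability arguments of Herman--Ocneanu \cite{HO} and R\o rdam \cite{Ror93}.

We do not know whether $M_{n^\infty}$ can be replaced by the Jiang--Su algebra $\mathcal Z$, since our construction uses the projection of trace $1-1/n$. Unlike \cite{ADHMNY}, we say nothing about non-simple algebras.

\subsection*{Structure of the paper}
Section~\ref{S:pre} gives a concrete criterion for Cartan subalgebras and collects the standard results we use. Section~\ref{S:cone} constructs $P$ and embeds it in a UHF algebra. Section~\ref{S:B} constructs the Cartan pair. Section~\ref{S:iso} identifies its ambient algebra and proves Theorem~\ref{A}. Section~\ref{S:app} contains the applications.

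\subsection*{Notation and standing assumptions}
We fix $n\geq2$ and write $\cU=M_{n^\infty}$. Tensor products are minimal. We fix a free ultrafilter $\omega$ and write $N_\omega$ for the norm ultrapower of $N$. A $*$-homomorphism and the map it induces on ultrapowers are denoted by the same letter. The symbols $\sim$ and $\precsim$ denote Murray--von Neumann equivalence and Cuntz subequivalence. An element is \emph{full} if it lies in no proper ideal.

\section{Preliminaries}\label{S:pre}

\subsection{Monomial algebras}
A unital subalgebra $D\subseteq M$ is \emph{Cartan} if it is maximal abelian, its normalizers generate $M$, and it is the range of a faithful conditional expectation. For a countable set $\Omega$, let $\Delta\colon\cB(\ell^2\Omega)\to\ell^\infty(\Omega)$ be the expectation onto the diagonal.

\begin{defn}
An operator on $\ell^2\Omega$ is \emph{monomial} if its matrix has at most one non-zero entry in each row and each column. A $C^*$-algebra $M\subseteq\cB(\ell^2\Omega)$ is \emph{monomial} if it is generated by monomial operators and $\Delta(M)\subseteq M$. We then put $D(M)=\Delta(M)$. We call $M$ \emph{separating} if $D(M)$ separates the points of $\Omega$, and \emph{unital} if it contains the identity operator.
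\end{defn}

Products and adjoints of monomial operators are monomial, so a monomial algebra is the closed span of its monomial elements.

\begin{lem}\label{lem:cartan}
If $M$ is a unital separating monomial algebra, then $D(M)$ is a Cartan subalgebra of $M$.
\end{lem}

\begin{proof}
Monomial operators normalize $\ell^\infty(\Omega)$, so those in $M$ normalize $D(M)$. The expectation $\Delta$ is faithful. An operator commuting with a family of diagonal operators that separates points is diagonal.
\end{proof}

An \'etale groupoid $\cG$ with compact unit space is \emph{amenable at infinity} if it acts on a compact Hausdorff space $Y$, with surjective anchor map, so that $\cG\ltimes Y$ is amenable \cite{AD}.

\begin{lem}\label{lem:cover}
The algebra $A$ of Theorem~\ref{A} is isomorphic to a unital monomial algebra that is contained in a nuclear monomial algebra.
\end{lem}

\begin{proof}
Fix a unit $x$. After trivializing the twist over the discrete set $\cG_x$, the regular representation $\pi_x$ acts on $\ell^2\cG_x$. It is faithful because $A$ is simple. Sections supported on bisections act as monomial operators, and $\Delta$ corresponds to restriction to the unit space. Hence $\pi_x(A)$ is monomial.

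Take $Y$ as above, pull $\Sigma$ back to $\cG\ltimes Y$, and choose $y\in Y$ over $x$. The reduced algebra of this twist is nuclear \cite{Takeishi}. Its regular representation at $y$ also acts on $\ell^2\cG_x$. The image is a nuclear monomial algebra containing $\pi_x(A)$.
\end{proof}

\subsection{Ultrapowers of $\cU$-stable algebras}
We use Kirchberg's $\varepsilon$-test \cite[Lemma A.1]{Kirchberg} freely. It says that countably many $*$-polynomial equations with coefficients in $N_\omega$ have a solution in $N_\omega$ if every finite subset has approximate solutions with fixed norm bounds. Now let $N$ be unital and separable with $N\cong N\otimes\cU$.

\begin{enumerate}[label=\textup{(U\arabic*)}]
\item\label{U1} Let $T\subseteq N_\omega$ be separable and self-adjoint, and let $r\in N_\omega\cap T'$ be a non-zero projection. Then $\cU$ embeds unitally in $r(N_\omega\cap T')r$, and any two such embeddings are unitarily equivalent there. Indeed, both commute with a third embedding, so uniqueness follows from the approximately inner flip of $\cU$ and the $\varepsilon$-test; see \cite{TW}.
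\item\label{U2} A unitary in $N_\omega$ with trivial $K_1$-class is homotopic to $1$ \cite{Jiang}. If $a,b\in N_\omega$ are positive and $a^{\oplus(m+1)}\precsim b^{\oplus m}$, then $a\precsim b$ \cite{Ror04}. The cited results apply because every separable subset of $N_\omega$ lies in a separable $\cU$-stable subalgebra.
\item\label{U3} If $N$ is simple and exact, then either $N$ is purely infinite, or it has stable rank one and strict comparison with respect to its tracial states \cite{Ror04}. In both cases, non-zero projections of $N$ with the same $K_0$-class are equivalent.
\end{enumerate}

We also need the one-sided intertwining theorem \cite[Proposition 7.2.1]{RorBook}.

\begin{thm}\label{thm:intertwine}
Let $\rho\colon B\to N$ be a unital embedding of separable $C^*$-algebras. If there is a unitary $u\in N_\omega\cap\rho(B)'$ with $u^*Nu\subseteq\rho(B_\omega)$, then $B\cong N$.
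\end{thm}

\subsection{The tensor shift}
We use two results from \cite{CGSTW}. The first is the classification of unital simple separable nuclear $\mathcal Z$-stable algebras satisfying the UCT by the Elliott invariant. The second is \cite[Corollary C]{CGSTW}. It implies that a unital separable nuclear algebra satisfying the UCT embeds unitally in $\cU$ if it has a faithful tracial state taking values in $\Z[1/n]$ on $K_0$.

\begin{lem}\label{lem:shift}
Let $Z\cong\cU$, let $U=\bigotimes_{i\geq1}Z$, and define $S\colon U\to U$ by $S(z)=1\otimes z$.
\begin{enumerate}
\item\label{shift:i} Let $L$ be a power of $n$. Then $U_\omega\cap U'$ contains projections $f_k$, $k\in\Z/L\Z$, with sum $1$ and $S(f_{k+1})=f_k$. It also contains a unital copy of $M_L$ that $S$ fixes pointwise.
\item\label{shift:ii} For every projection $p\in Z$ there are a unital embedding $\sigma\colon U\to\cU$ and $\bar w\in\cU$ such that $\bar w^*\bar w=\sigma(p\otimes1)$ and $\sigma(z)\bar w=\bar w\,\sigma(p\otimes z)$ for $z\in U$.
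\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde S$ be the two-sided shift on $\bigotimes_{i\in\Z}Z\cong\cU$.

\ref{shift:i} Let $c_m\in M_{n^m}$ be a cyclic permutation matrix, and let $\beta=\bigotimes_m\Ad(c_m\otimes1)$ act on $\bigotimes_m(M_{n^m}\otimes M_{n^m})$. All non-zero powers of $\tilde S$ and of $\beta$ are outer in the tracial representation. By Kishimoto's theorem \cite{Kishimoto}, two such automorphisms of a UHF algebra are outer conjugate. The automorphism $\beta$ has central sequences of both required kinds, and inner perturbations do not affect central sequences. Hence $\tilde S$ has them too. Approximate each term by an element of finitely many tensor factors, and apply a high power of $\tilde S$. This gives central sequences in $U$ with the same properties.

\ref{shift:ii} The crossed product by $\tilde S$ is nuclear and satisfies the UCT. Its canonical trace is faithful, and takes values in $\Z[1/n]$ on $K_0$ by the Pimsner--Voiculescu sequence. So it embeds unitally in $\cU$. Let $\sigma$ be the restriction of this embedding to $U$, and let $u\in\cU$ be the resulting unitary with $u^*\sigma(z)u=\sigma(S(z))$. Put $\bar w=u\,\sigma(p\otimes1)$.
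\end{proof}

\section{A quasidiagonal cone and a UHF algebra containing it}\label{S:cone}

From here on, $\Omega$ is countably infinite and $A\subseteq C\subseteq\cB(\ell^2\Omega)$ are separable unital monomial algebras, with $A$ simple and $C$ nuclear.

Choose finitely supported diagonal positive contractions $d_k$ such that $d_k\to1$ strongly and $\|[d_k,c]\|\to0$ for $c\in C$. These exist because a quasicentral approximate unit of the compact operators can be found in the convex hull of any approximate unit. Choose a dense sequence $(t_k)$ in $(0,1)$ and put $h_k=t_kd_k$. Choose non-empty finite sets $\Omega_k\supseteq\operatorname{supp}d_k$ such that $|\Omega_k|+1$ is a power of $n$. Put
\[
V_k=\cB(\ell^2\Omega_k),\qquad V=\bigoplus_kV_k,\qquad h=(h_k)_k\in\prod_kV_k.
\]
We write $1_k$ for the unit of $V_k$ and $1_{\leq k}=1_1+\dots+1_k$. For $g\in C_0(0,1]$ and $c\in C$, let
\[
\langle g,c\rangle=\bigl(g(h_k)c|_{\ell^2\Omega_k}\bigr)_k\in\prod_kV_k.
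\]
Let $R$ be the $C^*$-algebra generated by $1$, $V$ and these elements. It acts on $\ell^2(\bigsqcup_k\Omega_k)$.

\begin{lem}\label{lem:cone}
The map $g\otimes c\mapsto\langle g,c\rangle+V$ extends to an isomorphism from the unitization of $C_0((0,1],C)$ onto $R/V$.
\end{lem}

\begin{proof}
Since $\|[g(h_k),c]\|\to0$, the formula defines a $*$-homomorphism on $C_0((0,1],C)$. Along a subsequence with $t_k\to t$, the $k$-th component of $\sum_i\langle g_i,c_i\rangle$ converges strongly to $\sum_ig_i(t)c_i$. Hence the homomorphism is isometric. Its image has no unit, so its unital extension is injective as well.
\end{proof}

Let $q\colon R\to C$ be the quotient map by $V$ followed by evaluation at $t=1$. Put
\[
I=\ker q,\qquad P=q^{-1}(A).
\]

\begin{lem}\label{lem:P}
We have $I=\overline{(1-h)R}$, and the algebras $I\subseteq P\subseteq R$ are monomial.
\end{lem}

\begin{proof}
The closed right ideal $\overline{(1-h)R}\subseteq I$ contains $V$, because $1-h_k$ is invertible in $V_k$. By Lemma~\ref{lem:cone} it maps onto $I/V$, so it equals $I$. The element $\langle g,c\rangle$ is monomial if $c$ is, and $\Delta\langle g,c\rangle=\langle g,\Delta(c)\rangle$. Hence $R$ is monomial. So is $I$, because $1-h$ is diagonal, and so is $P=I+\{\langle\id,a\rangle:a\in A\}$.
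\end{proof}

\begin{prop}\label{prop:Z}
There are a unital separating monomial algebra $Z\cong\cU$ on a set $\Lambda$ and an injective $*$-homomorphism $\chi\colon R\to Z$ with the following properties.
\begin{enumerate}
\item The map $\chi$ sends monomial operators to monomial operators and commutes with $\Delta$.
\item The diagonal projection $p=\chi(1)$ has trace $1-1/n$.
\item The projections $\chi(1-1_{\leq k})$ tend to $0$ strongly and in trace.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\hat\Omega_k=\Omega_k\sqcup\{*\}$ and fix $o_k\in\Omega_k$. Let $\Lambda_0$ be the set of sequences in $\prod_k\hat\Omega_k$ that eventually agree with $(o_k)$. The algebra $\cU_0=\bigotimes_k\cB(\ell^2\hat\Omega_k)\cong\cU$ acts on $\ell^2\Lambda_0$. In its $k$-th factor, let $\epsilon_k$ be the projection onto $\delta_*$, and identify $V_k$ with the complementary corner. For $x=(x_j)\in R$, define the strong sum
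\[
\chi_k(x)=\sum_{j\geq k}\epsilon_k\epsilon_{k+1}\cdots\epsilon_{j-1}x_j.
\]
This is a unital $*$-homomorphism with kernel $1_{\leq k-1}R$. It preserves monomial operators and commutes with $\Delta$. Let $Z_k$ be the tensor product of the first $k-1$ factors of $\cU_0$ with $\chi_k(R)$. Since $\chi_k(x)=x_k+\epsilon_k\chi_{k+1}(x)$, the algebras $Z_k$ increase. The closure $Z_\infty$ of their union is monomial. It contains $\cU_0$, so it is separating.

For $j\geq k$, the projection $r_j=\epsilon_k\cdots\epsilon_j=\chi_k(1-1_{\leq j})$ is central in $Z_k$, and $(1-r_j)Z_k\subseteq\cU_0$. As $j\to\infty$, it tends to $0$ strongly and in the trace of $\cU_0$. A non-zero ideal of $Z_\infty$ meets some $Z_k$ non-trivially, and therefore meets $\cU_0$ non-trivially. So $Z_\infty$ is simple. Every tracial state of $Z_\infty$ satisfies $\tau(z)=\lim_j\tau((1-r_j)z)$ for $z\in Z_k$, so there is at most one. There is one, because each $Z_k$ has a finite-dimensional quotient.

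By Lemma~\ref{lem:cone}, $\chi_k(R)$ is an extension of a unitized cone over $C$ by $\bigoplus_{j\geq k}V_j$. It is therefore nuclear, satisfies the UCT, and has $K_1=0$. Its $K_0$-group is generated by the unit and by projections in $\chi_k(V)\subseteq\cU_0$. Hence $Z_\infty$ is nuclear, satisfies the UCT, and has $K_1=0$. The map $K_0(\cU_0)\to K_0(Z_\infty)$ is surjective, and the trace shows that it is injective.

By classification, $Z=Z_\infty\otimes\cU$ is isomorphic to $\cU$. Represent the second factor in the same way as $\cU_0$, and choose a diagonal projection $p'$ in it of trace $1-1/n$. Then $\chi(x)=\chi_1(x)\otimes p'$ has the required properties.
\end{proof}

\section{The Cartan pair $(B,D(B))$}\label{S:B}

Let $\Lambda'\subseteq\Lambda$ be the support of $p$, and fix a sequence $(\xi_i)_{i\in\Z}$ of distinct elements of $\Lambda'$. For $m\in\Z$, let $\Xi_m$ be the set of $\eta\in\Lambda^\Z$ such that $\eta_i\in\Lambda'$ for $i\leq0$, and $\eta_i=\xi_{i+m}$ for all but finitely many $i$. These sets are disjoint. Let $\Xi$ be their union.

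Write $z^{(i)}$ for the operator on $\ell^2\Xi$ that applies $z$ to the $i$-th coordinate. Here $z\in Z$ if $i\geq1$, and $z\in pZp$ if $i\leq0$. Define $W\delta_\eta=\delta_{\eta'}$, where $\eta'_i=\eta_{i+1}$, if $\eta_1\in\Lambda'$. Put $W\delta_\eta=0$ otherwise. Then $W$ maps $\ell^2\Xi_m$ onto $\ell^2\Xi_{m+1}$, and
\[
WW^*=1,\qquad W^*W=p^{(1)},\qquad z^{(i)}W=Wz^{(i+1)}.
\]

Let $U=\bigotimes_{i\geq1}Z^{(i)}$. From now on we write $p$ also for $p^{(1)}\in U$. Identifying $x\in R$ with $\chi(x)^{(0)}$, we obtain faithful representations of
\[
\cI=I\otimes U\ \subseteq\ \cP=P\otimes U\ \subseteq\ \cR=R\otimes U.
\]
We write $q$ also for the quotient map $\cR\to C\otimes U$. Its kernel is $\cI$, and $q(\cP)=A\otimes U$. The formula $\kappa(y)=W^*yW$ defines a $*$-homomorphism $\kappa\colon\cR\to U$ with
\[
\kappa(x\otimes z)=\chi(x)\otimes z,\qquad\kappa(1)=p,\qquad yW=W\kappa(y).
\]

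\begin{defn}
Let $B$ be the $C^*$-algebra generated by $\cP$ and $\cI W$.
\end{defn}

\begin{prop}\label{prop:B}
The algebra $B$ is unital, separable, simple, exact and $\cU$-stable. It is a separating monomial algebra, so $D(B)$ is a Cartan subalgebra of $B$.
\end{prop}

\begin{proof}
In this proof, products of subspaces denote closed linear spans.

\emph{Monomiality.} By Lemma~\ref{lem:P}, $B$ is generated by monomial operators. Put $X=\cI W\cP$. Then $X$ is a $\cP$-bimodule and $X^*X\subseteq\cP$. So $B$ is the closed span of the spaces $X^l(X^m)^*$ for $l,m\geq0$, where $X^0=\cP$. Put $Y=\chi(I)Z$ and $H=YY^*=\overline{\chi(1-h)Z\chi(1-h)}$. Moving each $W$ to the left, and using $\chi(P)Y=Y$, we obtain
\begin{align*}
X^m&=W^m\chi(P)^{(0)}Y^{(1)}\cdots Y^{(m)}\textstyle\bigotimes_{i>m}Z^{(i)},\\
\cC_m:=X^m(X^m)^*&=\chi(P)^{(-m)}H^{(1-m)}\cdots H^{(0)}U.
\end{align*}
Each tensor factor of $\cC_m$ is $\Delta$-invariant, so $\Delta(\cC_m)\subseteq\cC_m$. If $l\neq m$, then $X^l(X^m)^*$ maps $\ell^2\Xi_k$ into $\ell^2\Xi_{k+l-m}$, so $\Delta$ vanishes on it. Hence $B$ is monomial, and $D(B)$ lies in the closed span of the $\cC_m$.

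\emph{Separation.} Let $\eta,\eta'\in\Xi$ with $\eta_i\neq\eta_i'$. Choose $d\in D(Z)$ with $d(\eta_i)=1$ and $d(\eta'_i)=0$. If $i\geq1$, then $d^{(i)}$ separates $\eta$ from $\eta'$. If $i\leq0$, choose $k$ so large that $g=\chi(1_{\leq k})\in H$ equals $1$ at $\eta_i,\dots,\eta_0$. Then $(gd)^{(i)}g^{(i+1)}\cdots g^{(0)}\in\cC_{1-i}$ separates them. Now Lemma~\ref{lem:cartan} applies.

\emph{Simplicity.} Let $J$ be a non-zero ideal. A non-zero ideal meets every Cartan subalgebra non-trivially \cite{Renault,Armstrong}, so $J$ contains a positive $d\in D(B)$ of norm one. Choose $\eta$ with $d(\eta)>3/4$, and choose a diagonal $d'\in\sum_{m\leq M}\cC_m$ with $\|d-d'\|<1/4$. Take $g=\chi(1_{\leq k})$ equal to $1$ at $\eta_{-M},\dots,\eta_0$. The partial isometry
\[
t=(g^{(0)}W)^{M+1}=g^{(-M)}\cdots g^{(0)}W^{M+1}
\]
lies in $B$ and has $\delta_\eta$ in its range. Thus $t^*d't$ is an element of $U$ of norm greater than $1/2$, and it lies within $1/4$ of $t^*dt\in J$. So $B\to B/J$ is not isometric on the simple unital algebra $U$. This forces $J=B$.

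\emph{Exactness.} Since $y=W\kappa(y)W^*$ for $y\in\cP$, we have $B\subseteq C^*(U,W)$. The latter is a quotient of the Toeplitz--Pimsner algebra of the correspondence $pU$ over $U$. It is therefore nuclear \cite[Theorem 4.6.25]{BO}.

\emph{$\cU$-stability.} Let $x\in U_\omega\cap U'$ satisfy $S(x)=x$. Then $x$ commutes with $\cP$, and $xW=WpS(x)=Wx$. By Lemma~\ref{lem:shift}\ref{shift:i}, $B_\omega\cap B'$ contains a unital copy of $M_L$ for every power $L$ of $n$. Hence $B\cong B\otimes\cU$ \cite{TW}.
\end{proof}

The next lemma is the reason for choosing $p$ of trace less than one.

\begin{lem}\label{lem:full}
If $x\in I_\omega$ is a positive contraction, then $1-x$ is full in $B_\omega$.
\end{lem}

\begin{proof}
It suffices to treat $x\in I$ with uniform bounds. Put $c=1-x$ and $c'=(c-\frac1{2n})_+$. Since $q(c)=1$, we have $c'\neq0$. Let $\tau$ be a tracial state of $B$. The element $t=x^{1/2}W\in B$ satisfies $tt^*=x$ and $t^*t=\kappa(x)\leq p$. Hence $\tau(c)\geq1/n$ and $\tau(c')\geq1/(2n)$. By \ref{U3}, $1\precsim(c')^{\oplus(2n+1)}$. So there are $b_l\in\overline{c'B}$, $1\leq l\leq2n+1$, with $\sum_lb_l^*b_l=1$. Then $\sum_lb_l^*cb_l\geq1/(2n)$, which is the uniform bound we need.
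\end{proof}

\section{Cartan subalgebras for $A\otimes\cU$}\label{S:iso}

This section proves the following theorem. Together with Lemma~\ref{lem:cover}, it gives Theorem~\ref{A}.

\begin{thm}\label{thm:main}
Let $A\subseteq C$ be unital monomial algebras on a countable set, with $A$ separable and simple and $C$ nuclear. Then $A\otimes\cU$ has a Cartan subalgebra.
\end{thm}

We first reduce to the assumptions of Section~\ref{S:cone}. Replacing $\Omega$ by $\Omega\times\Z$, we may assume that $\Omega$ is infinite. Every separable subset of $C$ lies in a separable nuclear subalgebra of $C$, and also in a separable monomial subalgebra of $C$. Starting from $A$, alternate these two enlargements and take the closure of the union. This makes $C$ separable. By Proposition~\ref{prop:B}, it remains to prove that $B$ is isomorphic to $\AU:=A\otimes\cU$.

\subsection{Completing $W$ in the ultrapower}
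Let $(e_i)$ be an approximate unit of $I$ that is quasicentral in $R$. The projections $1_{\leq i}$ are central in $R$, so we may replace $e_i$ by $1_{\leq i}+(1-1_{\leq i})e_i$. Let $e\in I_\omega$ be the class of $(e_i)$. A sufficiently fast subsequence of $(e_i)$ defines $e'\in I_\omega$ with $e'e=e$. Both $e$ and $e'$ commute with $\cR$ and with $U_\omega$, and both act as units on $\cI$.

Let $\zeta\in U_\omega$ be the class of $(\kappa(1-1_{\leq i}))_i$. It is a projection, and it has trace zero by Proposition~\ref{prop:Z}. The formula
\[
\theta(q(y))=\kappa((1-e)y),\qquad y\in\cR,
\]
defines a completely positive contraction $\theta\colon C\otimes U\to\zeta U_\omega\zeta$.

\begin{lem}\label{lem:absorb}
Let $N$ be unital, separable and $\cU$-stable, and let $\pi\colon\cP\to N$ be a unital $*$-homomorphism. Let $g\in N_\omega\cap\pi(\cP)'$ be positive and full, with $\pi(\cI)g=0$. Let $T\subseteq N_\omega$ be a finite set with $Tg=0$. Then there is $v\in N_\omega$ such that
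\[
Tv=0,\qquad v^*v=\pi\kappa(1-e),\qquad\pi(y)v=v\,\pi\kappa(y)\quad(y\in\cP).
\]
\end{lem}

\begin{proof}
The algebra $A\otimes U$ acts on the right ideal $\overline{gN_\omega}$ by $q(y)\cdot b=\pi(y)b$. Fix a finite subset of $A\otimes U$ containing $1$. Below, $x$ ranges over this set. The three approximations are chosen in turn, and each can be made as good as we wish.

Since $C\otimes U$ is nuclear, $\theta(x)\approx\psi\varphi(x)$ for a unital completely positive map $\varphi$ into a matrix algebra and a completely positive map $\psi$ from that algebra into $\zeta U_\omega\zeta$. Take the square root of the Choi matrix of $\psi$, and replace $\varphi$ by a direct sum of copies of itself. We obtain finitely many $d_i\in\zeta U_\omega\zeta$ with
\[
\theta(x)\approx\sum_{i,j}\varphi_{ij}(x)d_i^*d_j.
\]
Fix a pure state $\mu$ of the simple infinite-dimensional algebra $A\otimes U$. Glimm's lemma \cite[Section 1.7]{BO} and Kadison transitivity give $c_i\in A\otimes U$ with $\mu(c_i^*xc_j)\approx\varphi_{ij}(x)$. Excision \cite[Theorem 1.4.10]{BO} and functional calculus give non-zero positive contractions $a,a_0\in A\otimes U$ with $aa_0=a_0$ and
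\[
a\,c_i^*xc_j\,a\approx\mu(c_i^*xc_j)a^2.
\]

Put $b_0=a_0\cdot g\geq0$. Since $a_0$ is full in $A\otimes U$ and $g$ commutes with $\pi(\cP)$, the ideal generated by $b_0$ contains $g$. So $b_0$ is full, and $1\precsim b_0^{\oplus m}$ for some $m$. Also $\zeta^{\oplus(m+1)}\precsim1$ in $U_\omega$. By \ref{U2}, $\pi(\zeta)\precsim b_0$. Hence there is $r\in\overline{b_0N_\omega}$ with $r^*r=\pi(\zeta)$, and $a\cdot r=r$. The element $v=\sum_i(c_i\cdot r)\pi(d_i)$ lies in $\overline{gN_\omega}$, so $Tv=0$. Moreover,
\[
v^*(x\cdot v)=\sum_{i,j}\pi(d_i)^*r^*\bigl((ac_i^*xc_ja)\cdot r\bigr)\pi(d_j)\approx\sum_{i,j}\mu(c_i^*xc_j)\pi(d_i^*d_j)\approx\pi\theta(x).
\]
The case $x=1$ bounds $\|v\|$. By the $\varepsilon$-test, there is $v$ with $Tv=0$ and $v^*\pi(y)v=\pi\kappa((1-e)y)$ for all $y\in\cP$. Since $e$ commutes with $\cP$, expanding the product shows that $(\pi(y)v-v\pi\kappa(y))^*(\pi(y)v-v\pi\kappa(y))=0$.
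\end{proof}

Let $f$ be a minimal projection in a unital copy of $M_n$ in $U_\omega\cap U'$. Both $f$ and $1-f$ are full in $U_\omega$, which commutes with $e'$. By Lemma~\ref{lem:full}, the elements $(1-e')f$ and $(1-e')(1-f)$ are full in $B_\omega$. Apply Lemma~\ref{lem:absorb} to the inclusion $\cP\subseteq B$, with $g=(1-e')f$ and $T=\{e,1-f\}$. We fix the resulting $v$ and put
\[
w=e^{1/2}W+v\in B_\omega,\qquad p_0=1-ww^*,
\]
where $e^{1/2}W$ is the class of the sequence $(e_i^{1/2}W)$ in $B$.

\begin{lem}\label{lem:w}
\begin{enumerate}
\item\label{w:i} We have $w^*w=p$. Moreover, $yw=w\kappa(y)$ for $y\in\cP$, and $yw=yW$ for $y\in\cI$.
\item\label{w:ii} The formula $j(q(y))=yp_0$ defines a unital $*$-homomorphism $j\colon A\otimes U\to p_0B_\omega p_0$, and $y=j(q(y))+w\kappa(y)w^*$ for $y\in\cP$.
\item\label{w:iii} In $B_\omega$ we have $p_0\sim1-p$ and $1-p_0\sim p_0^{\oplus(n-1)}$.
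\end{enumerate}
\end{lem}

\begin{proof}
\ref{w:i} Since $ev=0$, we have $w^*w=\kappa(e)+\kappa(1-e)=p$. Both summands of $w$ satisfy the second relation. For $y\in\cI$ we have $ye^{1/2}=y$, and so $yv=ye^{1/2}v=0$. This gives the third.

\ref{w:ii} For $y\in\cP$ we have $yww^*=w\kappa(y)w^*$. Taking adjoints shows that $p_0$ commutes with $\cP$. For $y\in\cI$ we have $yww^*y^*=yWW^*y^*=yy^*$, so $yp_0=0$.

\ref{w:iii} The non-zero element $(1-e')(1-f)$ annihilates $w$ from the left, so $p_0\neq0$. Lift $w$ to partial isometries $w_i\in B$ with $w_i^*w_i=p$. For $\omega$-almost all $i$, the projection $1-w_iw_i^*$ is non-zero and has the $K_0$-class of $1-p$. So $p_0\sim1-p$ by \ref{U3}. Finally, $1-p_0\sim p$, and $p\sim(1-p)^{\oplus(n-1)}$ in $U$.
\end{proof}

\subsection{Stability of the completed shift}
Put $F=B_\omega\cap U'$. For a unitary $x\in F$, let
\[
\lambda(x)=wxw^*+p_0=1+w(x-1)w^*.
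\]
By Lemma~\ref{lem:w}\ref{w:i}, $\lambda$ is a contractive endomorphism of the unitary group of $F$, and $\lambda(x)w=wx$.

\begin{lem}\label{lem:stable}
For every unitary $u\in F$ there is a unitary $x\in F$ with $x=u\lambda(x)$.
\end{lem}

\begin{proof}
We first note that a path of unitaries in $B_\omega$ with endpoints in $F$ can be replaced by a path in $F$ with the same endpoints and length. Indeed, by \ref{U1} there is a unital copy of $U$ commuting with the path. Again by \ref{U1}, some unitary commuting with the endpoints conjugates this copy onto $U$. Conjugate the path by that unitary.

By the $\varepsilon$-test, it suffices to show that $\delta(u):=\inf_x\|x-u\lambda(x)\|$ is zero. This number does not change if $u$ is replaced by $y^*u\lambda(y)$ for a unitary $y\in F$. In particular, $\delta(\lambda(u))=\delta(u)$.

\emph{Step 1: the class in $K_1$.} In $K_1(B_\omega)$ we have $[\lambda(u)]=[1+p(u-1)]$. Since $u$ commutes with $U$ and $p$ has trace $1-1/n$, this gives $n[\lambda(u)]=(n-1)[u]$. So $[y^*u\lambda(y)]=0$ for $y=u^n$. By \ref{U2}, we may therefore assume that $u$ is homotopic to $1$ in $F$.

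\emph{Step 2: a short path.} Fix a power $L$ of $n$. Put $u_0=1$ and $u_k=u\lambda(u)\cdots\lambda^{k-1}(u)$. Choose unitaries $y_0=u_L,y_1,\dots,y_M=1$ in $F$ with $\|y_i-y_{i+1}\|\leq1$. For $K\geq1$, the projection $r=w^K(w^*)^K\leq1-p_0$ is equivalent to $p^{\otimes K}\in U$. We have $\lambda^K(y_i)=a_i+(1-r)$ for unitaries $a_i\in rB_\omega r$, with $a_M=r$.

By Lemma~\ref{lem:w}\ref{w:iii}, for large $K$ there are $2M$ mutually orthogonal copies of $r$ under $p_0$. We can then work in $M_{2M+1}(rB_\omega r)$, viewed as a corner of $B_\omega$. The usual rotations give paths of length at most $\pi$
\begin{align*}
&\text{from }\diag(a_0,1,\dots,1)\text{ to }\diag(a_0,a_1^*,a_1,\dots,a_M^*,a_M),\\
&\text{from }\diag(a_0,a_0^*,\dots,a_{M-1},a_{M-1}^*,a_M)\text{ to }1.
\end{align*}
The end of the first path is within distance $1$ of the start of the second. Hence $\lambda^K(u_L)$ is joined to $1$ by a path of length at most $8$, which we may take in $F$. Replacing $u$ by $\lambda^K(u)$ replaces $u_L$ by $\lambda^K(u_L)$. So we may assume that there are unitaries $g_0=u_L,g_1,\dots,g_L=1$ in $F$ with $\|g_k-g_{k+1}\|\leq8/L$.

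\emph{Step 3: a Rokhlin tower.} Elements of $U$ commute with $F$, and $zw=wS(z)$ for $z\in U$. So Lemma~\ref{lem:shift}\ref{shift:i} and the $\varepsilon$-test give projections $f_k\in F$, $k\in\Z/L\Z$, with sum $1$ and $wf_k=f_{k+1}w$, which commute with all $\lambda^i(u)$ and $\lambda^i(g_l)$. Put
\[
x=\sum_{k=0}^{L-1}u_k\lambda^k(g_k)f_k.\qquad\text{Then}\qquad u\lambda(x)=\sum_{k=0}^{L-1}u_{k+1}\lambda^{k+1}(g_k)f_{k+1}.
\]
On $f_k$ with $0<k<L$, the two unitaries differ by at most $\|g_k-g_{k-1}\|$. On $f_0$ they are $u_L$ and $u_L\lambda^L(g_{L-1})$. Thus $\delta(u)\leq8/L$, and $L$ was arbitrary.
\end{proof}

\subsection{The isomorphism}
Take $\sigma$ and $\bar w$ from Lemma~\ref{lem:shift}\ref{shift:ii}, and regard $\cU$ as $1\otimes\cU\subseteq\AU$. The projection $\bar p_0=1-\bar w\bar w^*$ has trace $1/n$ and commutes with $\sigma(U)$. In particular, $\AU\cong M_n(A\otimes\bar p_0\cU\bar p_0)$ and $\bar p_0\cU\bar p_0\cong\cU$. Define $\bar\jmath\colon A\otimes U\to\AU$ by $\bar\jmath(a\otimes z)=a\otimes\sigma(z)\bar p_0$.

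\begin{prop}\label{prop:Theta}
There is a unital embedding $\Theta\colon\AU\to B_\omega$ with $\Theta\circ\bar\jmath=j$, $\Theta\circ\sigma=\id_U$ and $\Theta(\bar w)=w$. Its image contains $B$.
\end{prop}

\begin{proof}
By \ref{U1}, choose a unital embedding $\psi$ of $\bar p_0\cU\bar p_0$ into $p_0B_\omega p_0\cap j(A\otimes1)'$. Again by \ref{U1}, we may conjugate $\psi$ so that $\psi(\sigma(z)\bar p_0)=zp_0$ for $z\in U$. Together with $j|_{A\otimes1}$, this defines a unital $*$-homomorphism $\bar p_0\AU\bar p_0\to p_0B_\omega p_0$. By Lemma~\ref{lem:w}\ref{w:iii}, it extends to a unital $*$-homomorphism $\Theta_0\colon\AU\to B_\omega$, and $\Theta_0\circ\bar\jmath=j$. Applying \ref{U1} in the corner $(1-p_0)B_\omega(1-p_0)$, we may also arrange that $\Theta_0\circ\sigma=\id_U$.

The partial isometry $w_1=\Theta_0(\bar w)$ has the same initial and final projections as $w$, and $zw_1=w_1\kappa(z)$ for $z\in U$. Hence $u=w_1w^*+p_0$ is a unitary in $F$ with $uw=w_1$. Take $x=u\lambda(x)$ from Lemma~\ref{lem:stable}. Then
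\[
xp_0=up_0=p_0,\qquad x^*w_1x=x^*u\lambda(x)w=w.
\]
So $\Theta=\Ad(x^*)\circ\Theta_0$ satisfies the three equations. It is injective because $\AU$ is simple. By Lemma~\ref{lem:w}, its image contains $\cP$ and $\cI W=\cI w$, and therefore $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho\colon B\to\AU$ be the restriction of $\Theta^{-1}$ to $B$. We verify the hypothesis of Theorem~\ref{thm:intertwine}. Applying $\Theta^{-1}$ to Lemma~\ref{lem:w} gives, for $y\in\cP$ and $y'\in\cI$,
\[
\rho(y)\bar w=\bar w\,\rho\kappa(y),\qquad\rho(y)\bar p_0=\bar p_0\rho(y)=\bar\jmath(q(y)),\qquad\rho(y'W)=\rho(y')\bar w.
\]
In particular, $\rho(w)=\rho(e)^{1/2}\bar w+\rho(v)$ in $(\AU)_\omega$.

The projection $g=\bar p_0\rho(1-f)$ commutes with $\rho(\cP)$ and annihilates $\rho(\cI)$. It is full, because $\bar p_0$ is full and commutes with $\rho(U_\omega)$. Apply Lemma~\ref{lem:absorb} to $\rho|_\cP$, with this $g$ and $T=\{1-\bar p_0,\rho(f)\}$. Call the resulting element $\bar v$. Consider the paths
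\begin{align*}
&\rho(1-t+te)^{1/2}\bar w+t^{1/2}\bar v,&&0\leq t\leq1,\\
&\rho(e)^{1/2}\bar w+\cos(t)\,\bar v+\sin(t)\,\rho(v),&&0\leq t\leq\pi/2.
\end{align*}
In each, the summands have mutually orthogonal ranges. This follows from $\bar p_0\bar v=\bar v$, $\rho(f)\bar v=0$, $fv=v$ and $ev=0$. Together they therefore form a path $(w_t)$ from $\bar w$ to $\rho(w)$ with
\[
w_t^*w_t=\rho(p),\qquad\rho(y)w_t=w_t\,\rho\kappa(y)\quad(y\in\cP).
\]
The projections $1-w_tw_t^*$ form a continuous path in $(\AU)_\omega\cap\rho(\cP)'$. Hence this commutant contains a unitary $x$ with $x\bar p_0x^*=\rho(p_0)$. For $y\in\cP$ we get
\[
x\,\bar\jmath(q(y))\,x^*=\rho(y)\rho(p_0)=\rho\bigl(j(q(y))\bigr)=\rho\Theta\bigl(\bar\jmath(q(y))\bigr).
\]
So $\Theta_1=\Ad(x^*)\circ\rho\circ\Theta$ agrees on $A\otimes\bar p_0$ with the inclusion $\AU\subseteq(\AU)_\omega$.

By \ref{U1}, a further unitary conjugation makes $\Theta_1$ agree with the inclusion on $A\otimes\bar p_0\cU\bar p_0$. Choose $n\times n$ matrix units $e_{ij}\in\cU$ with $e_{11}=\bar p_0$. The unitary $\sum_ie_{i1}\Theta_1(e_{1i})$ then conjugates $\Theta_1$ to the inclusion on all of $\AU$. We have thus found a unitary $u\in(\AU)_\omega$ with
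\[
u^*au=\rho(\Theta(a))\in\rho(B_\omega)\qquad(a\in\AU).
\]
Since $\Theta(\rho(b))=b$ for $b\in B$, the unitary $u$ commutes with $\rho(B)$. Theorem~\ref{thm:intertwine} gives $B\cong\AU$. The image of $D(B)$ is a Cartan subalgebra of $\AU$.
\end{proof}

\section{Group algebras and self-similar graphs}\label{S:app}

\subsection{Group algebras}\label{ssec:groups}

\begin{proof}[Proof of Theorem~\ref{B}]
An exact group acts amenably on a compact space \cite[Theorem 5.1.7]{BO}, so the first statement is a case of Theorem~\ref{A}.

Now let $G=\F_k$. This group is exact, and $C^*_r(\F_k)$ is simple with a unique tracial state \cite{Powers}. So $C^*_r(\F_k)\otimes\cU$ has a unique tracial state $\tau$. The associated factor is the tensor product of $L(\F_k)$ with the hyperfinite $\mathrm{II}_1$ factor, and it has no Cartan subalgebra by \cite{OP}.

Let $C(X)$ be any Cartan subalgebra of $C^*_r(\F_k)\otimes\cU$, with expectation $\Phi$. The measure $\mu$ given by $\tau|_{C(X)}$ is invariant under the Weyl groupoid. Hence $\mu\circ\Phi$ is a trace, and so it equals $\tau$. Suppose that $\mu$-almost every unit had trivial isotropy. Then the factor would be the twisted von Neumann algebra of the orbit relation, in which $L^\infty(X,\mu)$ is Cartan \cite{FM}. So the isotropy is non-trivial on a set of positive measure. In particular, the Weyl groupoid is not principal, and $C(X)$ is not a $C^*$-diagonal.
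\end{proof}

\subsection{Self-similar graphs}\label{ssec:ss}
We use the notation of \cite[Section 2]{ADHMNY}. Recall that $(G,E)$ is \emph{pseudo-free} if $g\cdot\mu=\mu$ and $g|_\mu=1_G$, for a finite path $\mu$, force $g=1_G$. In this case $\cG_{G,E}$ is Hausdorff \cite{EP}.

\begin{proof}[Proof of Theorem~\ref{C}]
Fix an infinite path $x$ and put $\Omega=(\cG_{G,E})_x$. As in Lemma~\ref{lem:cover}, the regular representation identifies $A$ with a unital monomial algebra on $\Omega$. Let $u_g$ and $s_e$ be the images of the canonical generators of $C^*_r(\cG_{G,E})$, for $g\in G$ and $e\in E^1$. The algebra $C$ generated by these operators and $\ell^\infty(\Omega)$ is monomial and contains $A$. By Theorem~\ref{thm:main}, it suffices to show that $C$ is nuclear.

The unitaries $u_g$ permute the basis. Suppose that $u_g$ fixes $\delta_\gamma$, and let $y$ be the range of $\gamma$. Then the arrow $(g\cdot y;[g|_y],0;y)$ is a unit. So $g\cdot y=y$ and $g|_{y(0,m)}=1_G$ for large $m$, which gives $g=1_G$. Thus $G$ acts freely on $\Omega$, and $\ell^\infty(G)$ embeds unitally and equivariantly in $\ell^\infty(\Omega)$. Since $G$ is exact, the full crossed product $\ell^\infty(\Omega)\rtimes G$ is nuclear. So is its quotient $C_0=C^*(\ell^\infty(\Omega),u_g:g\in G)$.

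Let $X$ be the closure of $\sum_es_eC_0$. We have $u_gs_e=s_{g\cdot e}u_{g|_e}$, and $ds_e=s_e(s_e^*ds_e)$ for $d\in\ell^\infty(\Omega)$. Hence $X$ is a $C_0$-bimodule with $X^*X\subseteq C_0$. So $C$ is a quotient of the Toeplitz--Pimsner algebra of $X$, which is nuclear \cite[Theorem 4.6.25]{BO}.
\end{proof}

\begin{exa}
Let $G$ be a non-trivial countable exact $C^*$-simple group. Let $E$ have one vertex and $n$ loops, and put $g\cdot e=e$ and $g|_e=g$. Then
\[
C^*_r(\cG_{G,E})=C^*_r(G)\otimes\mathcal O_n,
\]
and the core is $C^*_r(G)\otimes\cU$. Both algebras are simple and absorb $\cU$, so both have Cartan subalgebras by Theorem~\ref{C}.

Here the interior of the isotropy is $G\times E^\infty$. Since $G$ has no non-trivial abelian normal subgroup, every open abelian normal subgroupoid lies in the unit space. The algebra $C(E^\infty)$ of the unit space commutes with $C^*_r(G)$, so it is not maximal abelian. These Cartan subalgebras therefore cannot be obtained by the subgroupoid method of \cite{ADHMNY,DWZ}.
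\end{exa}

\begin{thebibliography}{99}

\bibitem{AD} C.~Anantharaman-Delaroche, ``Exact groupoids,'' arXiv:1605.05117.

\bibitem{ADHMNY} D.~Archey, A.~Duwenig, S.~Hua, K.~McCormick, R.~Norton and D.~Yang, ``Cartan subalgebras in self-similar graph $C^*$-algebras,'' arXiv:2606.18204.

\bibitem{Armstrong} B.~Armstrong, ``A uniqueness theorem for twisted groupoid $C^*$-algebras,'' \emph{J. Funct. Anal.} \textbf{283} (2022).

\bibitem{BL} S.~Barlak and X.~Li, ``Cartan subalgebras and the UCT problem,'' \emph{Adv. Math.} \textbf{316} (2017), 748--769.

\bibitem{BNRSW} J.~Brown, G.~Nagy, S.~Reznikoff, A.~Sims and D.~Williams, ``Cartan subalgebras in $C^*$-algebras of Hausdorff \'etale groupoids,'' \emph{Integral Equations Operator Theory} \textbf{85} (2016), 109--126.

\bibitem{BO} N.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis and S.~White, ``Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras,'' arXiv:2307.06480.

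\bibitem{DGNRW} A.~Duwenig, E.~Gillaspy, R.~Norton, S.~Reznikoff and S.~Wright, ``Cartan subalgebras for non-principal twisted groupoid $C^*$-algebras,'' \emph{J. Funct. Anal.} \textbf{279} (2020).

\bibitem{DWZ} A.~Duwenig, D.~Williams and J.~Zimmerman, ``Non-traditional Cartan subalgebras in twisted groupoid $C^*$-algebras,'' \emph{Int. Math. Res. Not.} (2025), no.~4.

\bibitem{ES} S.~Evington and P.~Sibbel, ``Every classifiable simple $C^*$-algebra has a $C^*$-diagonal,'' arXiv:2611.04648.

\bibitem{EP} R.~Exel and E.~Pardo, ``Self-similar graphs, a unified treatment of Katsura and Nekrashevych $C^*$-algebras,'' \emph{Adv. Math.} \textbf{306} (2017), 1046--1129.

\bibitem{FM} J.~Feldman and C.~Moore, ``Ergodic equivalence relations, cohomology, and von Neumann algebras. II,'' \emph{Trans. Amer. Math. Soc.} \textbf{234} (1977), 325--359.

\bibitem{Goodearl} K.~Goodearl, ``Notes on a class of simple $C^*$-algebras with real rank zero,'' \emph{Publ. Mat.} \textbf{36} (1992), 637--654.

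\bibitem{HO} R.~Herman and A.~Ocneanu, ``Stability for integer actions on UHF $C^*$-algebras,'' \emph{J. Funct. Anal.} \textbf{59} (1984), 132--144.

\bibitem{Jiang} X.~Jiang, ``Nonstable $K$-theory for $\mathcal Z$-stable $C^*$-algebras,'' arXiv:math/9707228.

\bibitem{Joseph} M.~Joseph, ``Continuum of allosteric actions for non-amenable surface groups,'' \emph{Ergodic Theory Dynam. Systems} \textbf{44} (2024).

\bibitem{Kirchberg} E.~Kirchberg, ``Central sequences in $C^*$-algebras and strongly purely infinite algebras,'' in \emph{Operator Algebras: The Abel Symposium 2004}, Springer, 2006, 175--231.

\bibitem{Kishimoto} A.~Kishimoto, ``The Rohlin property for automorphisms of UHF algebras,'' \emph{J. Reine Angew. Math.} \textbf{465} (1995), 183--196.

\bibitem{Kumjian} A.~Kumjian, ``On certain Cuntz--Pimsner algebras,'' \emph{Pacific J. Math.} \textbf{217} (2004), 275--289.

\bibitem{Li} X.~Li, ``Every classifiable simple $C^*$-algebra has a Cartan subalgebra,'' \emph{Invent. Math.} \textbf{219} (2020), 653--699.

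\bibitem{LR} X.~Li and J.~Renault, ``Cartan subalgebras in $C^*$-algebras. Existence and uniqueness,'' \emph{Trans. Amer. Math. Soc.} \textbf{372} (2019), 1985--2010.

\bibitem{MS} H.~Matui and Y.~Sato, ``Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras,'' \emph{Acta Math.} \textbf{209} (2012), 179--196.

\bibitem{OP} N.~Ozawa and S.~Popa, ``On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra,'' \emph{Ann. of Math.} \textbf{172} (2010), 713--749.

\bibitem{Powers} R.~Powers, ``Simplicity of the $C^*$-algebra associated with the free group on two generators,'' \emph{Duke Math. J.} \textbf{42} (1975), 151--156.

\bibitem{Renault} J.~Renault, ``Cartan subalgebras in $C^*$-algebras,'' \emph{Irish Math. Soc. Bull.} \textbf{61} (2008), 29--63.

\bibitem{Ror93} M.~R\o rdam, ``Classification of inductive limits of Cuntz algebras,'' \emph{J. Reine Angew. Math.} \textbf{440} (1993), 175--200.

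\bibitem{RorBook} M.~R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem{Ror04} M.~R\o rdam, ``The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras,'' \emph{Internat. J. Math.} \textbf{15} (2004), 1065--1084.

\bibitem{Takeishi} T.~Takeishi, ``On nuclearity of $C^*$-algebras of Fell bundles over \'etale groupoids,'' \emph{Publ. Res. Inst. Math. Sci.} \textbf{50} (2014), 251--268.

\bibitem{TW} A.~Toms and W.~Winter, ``Strongly self-absorbing $C^*$-algebras,'' \emph{Trans. Amer. Math. Soc.} \textbf{359} (2007), 3999--4029.

\bibitem{Voi91} D.~Voiculescu, ``A note on quasi-diagonal $C^*$-algebras and homotopy,'' \emph{Duke Math. J.} \textbf{62} (1991), 267--271.

\bibitem{Voi96} D.~Voiculescu, ``The analogues of entropy and of Fisher's information measure in free probability theory III: The absence of Cartan subalgebras,'' \emph{Geom. Funct. Anal.} \textbf{6} (1996), 172--199.

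\end{thebibliography}

\end{document}
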